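# LANDAU HAMILTONIANS WITH RANDOM POTENTIALS: THE LOCALIZATION LENGTH AND THE EXPONENT 7/3

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study a two-dimensional Landau Hamiltonian with an analytic random potential whose saddle points have random heights. We prove that, at distance $|E|$ from a Landau level, the localization length is $B^{-1}|E|^{-7/3}$ up to a factor $B^{o(1)}$, throughout the semiclassical range $B^{-1+o(1)}\le |E|\ll 1$. This law was predicted by Mil'nikov and Sokolov in 1988. The upper and lower bounds hold with high probability for the Green's function of samples of any size between $B^2$ and a stretched exponential of $B$. The upper bound also holds in infinite volume, where the spectrum at these energies is pure point. The lower bound uses near-critical percolation, an index theorem, and analytic continuation in the saddle heights.

Key-Words: Landau Hamiltonians, random operators, localization length, percolation.

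## 1 Introduction

The passage from one quantum Hall plateau to the next is governed by the growth of the localization length $\xi$ near the center of a Landau band. For a strong field $B$ and a smooth potential there is a standard semiclassical picture of this growth. An electron whose energy differs from a Landau level by $E$ drifts along level lines of the potential. These close up on the percolation length $|E|^{-4/3}$ [Tr]. Mil'nikov and Sokolov [MS] argued that, to travel further, the electron tunnels through one saddle point per percolation length, each time with amplitude $e^{-cB|E|}$. They concluded that

$$\xi\sim B^{-1}|E|^{-7/3}.\tag{1.1}$$

Their argument presupposes $|E|\gg 1/B$. It ignores interference between paths, and its count of tunneling events has been questioned [KHA]. See [Hu] for a review.

Localization away from the Landau levels was proved by Combes and Hislop [CH] and by Wang [W]. Germinet and Klein [GK] reduced the excluded window to $O(B^{-1}\log B)$. Combes and Hislop point out that their method does not estimate the power law divergence of $\xi$. In the opposite direction, localization must fail somewhere in each band [BES, GKS], and there is a general inequality for the exponents of finite-size scaling lengths [CCFS]. To our knowledge, matching upper and lower bounds on $\xi$ have not been obtained for any random Landau Hamiltonian.

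In this paper we prove (1.1), from both sides and in every fixed Landau band, for a continuum version of the Chalker–Coddington network with random saddle heights [CC, LWK]. No one-band approximation is made.

The upper bound on $\xi$ uses the percolating ribbons of [CH], together with a tunneling estimate of the sharp order $e^{-cB|E|}$.

The main difficulty is the lower bound, which must exclude cancellations in an exponentially small quantity. We show that moving about $R|E|^{4/3}$ saddles by $O(|E|)$ opens a chiral channel across a sample of size $R$. An index theorem then forces the Green's function to be large. As a function of the displacement of these saddles, the Green's function is meromorphic, with about $B|E|$ nearby poles per saddle. Undoing the displacement can therefore reduce it by at most about $\exp(-B|E|^{7/3}R)$. No sum over paths is needed.

Our results stop short of the critical point. They do not cover $|E|\lesssim 1/B$, where numerical work indicates a different exponent [SO]. Also, the lower bound on $\xi$ is proved for samples of size up to $\exp(B^{c})$, and not in the limit $R\to\infty$ at fixed $B$.

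Section 2 contains the model and the results. In section 3 we prove a local Wegner estimate and use it to count poles. Section 4 gives the percolation, decay and transmission estimates, and section 5 the proofs of the main theorems. Two analytic lemmas are proved in the appendix.

## 2 The Model and the Main Results

Let $H_A=(p-A)^2$ on $L^2(\mathbb R^2)$, with $A=\frac B2(-x_2,x_1)$. Its eigenvalues are the Landau levels $E_n(B)=(2n+1)B$. We fix $n\ge0$ and measure energies from $E_n(B)$:

$$h=H_A-E_n(B),\qquad H_\omega=h+V_\omega .$$

The potential is

$$V_\omega(x)=V_0(x)+\sum_{i\in\mathbb Z^2}\big[\lambda_i\,u(x-i)+\mu_i\,v(x-i)\big],\qquad V_0=\cos2\pi x_1+\cos2\pi x_2 .$$

The saddle points of $V_0$ form the set $\mathcal S=\mathbb Z^2+\{e_1/2,\,e_2/2\}$. We assume the following.

**(V1)** The functions $u,v$ are nonnegative on $\mathbb R^2$. They are holomorphic and $O(e^{-|\mathrm{Re}\,x|})$ for $|\mathrm{Im}\,x_1|,|\mathrm{Im}\,x_2|<1$. On $\mathcal S$ we have $\nabla u=\nabla v=0$ and $v=0$. Moreover $u=1$ at $e_1/2$ and $e_2/2$, and $u=0$ on the rest of $\mathcal S$. Finally, $v\ge c\,\mathrm{dist}(\cdot,\mathcal S)^2$ on $[-1,1]^2$ for some $c>0$.

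**(V2)** The $\lambda_i,\mu_i$ are independent, with a common even density $g$ that is supported and Lipschitz on $[-M,M]$, and $g(0)>0$. The constant $M\le1$ is independent of $B$. It is so small that $V_\omega-V_0$ and its Hessian are bounded by $1$ for all couplings in $[-M,M]$.

For example, with $\mathrm{sinc}\,t=\sin t/t$ and $u_0=e^{-x\cdot x}\,\mathrm{sinc}^2(2\pi x_1)\,\mathrm{sinc}^2(2\pi x_2)$, one may take

$$u=u_0(\cdot-e_1/2)+u_0(\cdot-e_2/2),\qquad v=e^{-x\cdot x}\big[\cos^2\pi(x_1+x_2)+\cos^2\pi(x_1-x_2)\big].$$

The two saddles $i+e_1/2$ and $i+e_2/2$ of $V_\omega$ have height $\lambda_i$. The $\mu_i$ deform the level lines without changing these heights. The $n$th band is contained in $[-3,3]$.

Let $\Lambda_L(x)=x+(-L,L)^2$ and $\Lambda_L=\Lambda_L(0)$. For a square $\Lambda$, let $H_\Lambda$ be the Dirichlet restriction of $H_\omega$. For an integer $R$ we define the transmission amplitude and the finite-area localization length by

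$$T_R(E)=\big\|1_{\Lambda_R}(H_{\Lambda_{3R}}-E)^{-1}1_{\Lambda_{3R}\setminus\Lambda_{2R}}\big\|,\qquad \xi_R(E)=\frac{R}{|\log T_R(E)|}.$$

**Theorem 2.1.** *Assume (V1)–(V2). There is $\varepsilon_0>0$ such that for every $\kappa\in(0,1)$ the following holds for all large $B$. If*

$$B^{-1+\kappa}\le|E|\le\varepsilon_0,\qquad B^2\le R\le\exp(B^{\kappa/40}),\tag{2.1}$$

*then with probability at least $1-B^{-\kappa/40}$,*

$$\exp\big(-B^{1+\kappa}|E|^{7/3}R\big)\le T_R(E)\le\exp\big(-B^{1-\kappa}|E|^{7/3}R\big).\tag{2.2}$$

*In particular, if $E=\pm B^{-a}$ with $0<a<1$, and $R=\lceil B^b\rceil$ with $b\ge2$, then*

$$\frac{\log\xi_R(E)}{\log B}\longrightarrow\frac73\,a-1\quad\text{in probability as }B\to\infty .$$

**Theorem 2.2.** *Assume (V1)–(V2), and let $\kappa\in(0,1)$. For all large $B$, almost surely, the spectrum of $H_\omega$ in $\{B^{-1+\kappa}\le|E|\le3\}$ is pure point. Every eigenfunction $\psi$ with eigenvalue $E$ in this set satisfies*

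$$\limsup_{|x|\to\infty}\frac{\log\|\psi\|_{L^2(\Lambda_1(x))}}{|x|}\le-B^{1-\kappa}|E|^{7/3}.$$

We make two remarks. First, the potential is chosen so that its level sets realize site percolation on the triangular lattice, where the critical exponents are theorems. The exponents enter only through (P1) and (P2) of section 4. Second, the lower bound in (2.2) is not caused by the boundary conditions. It holds for the infinite-volume Green's function as well; see (5.5).

We conclude this section with some conventions. We put $\sigma=\kappa/10$ and always take $B$ large. Constants $C,c>0$ depend only on $n,\kappa,u,v,g$. We write $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$, and $\nabla_A=\nabla-iA$. The sample size $R$ always satisfies (2.1).

We give the proofs for $E>0$. For $E<0$ one exchanges primal and dual edges and reverses the signs of the saddle heights and of their displacements.

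We shall often use Caccioppoli's inequality. If $(h+F)\psi=f$ on $\Omega'$, with $|F|\le 2B$ and $\mathrm{dist}(\Omega,\mathbb R^2\setminus\Omega')\ge B^{-1/2}$, then

$$\|\nabla_A\psi\|_\Omega\le CB^{1/2}\|\psi\|_{\Omega'}+C\|f\|_{\Omega'}.\tag{2.3}$$

## 3 Wegner Estimate

We need a bound on the local density of states that is almost linear in $B$ and uniform in the saddle heights. Let $\Lambda$ be a square with integer corners. Fix all couplings in $[-2M,2M]$, except the $\mu_j$ with $j\in\bar\Lambda$. Let $\mathbb E_\mu$ and $\mathbb P_\mu$ refer to these remaining variables.

We use the spectral averaging lemma [CH, section 3]. If $v\ge0$ is bounded, $\|\phi\|=1$, and $v\ge d>0$ on the support of $\phi$, then for any self-adjoint $H_0$ and any interval $J$,

$$\int\langle\phi,1_J(H_0+\mu v)\phi\rangle\,d\mu\le|J|/d.\tag{3.1}$$

**Theorem 3.1.** *If $w>0$ is Lipschitz with $|\nabla w|\le w$, and $J\subset[-10,10]$ is an interval, then*

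$$\mathbb E_\mu\,\mathrm{Tr}\big(w\,1_J(H_\Lambda)\big)\le C|J|\,B\log B\int_\Lambda w .$$

*Proof.* Tile $\Lambda$ by squares $Q$ with centers $x_Q$ and side $b$, where $1/b$ is an integer and $b^2B$ is comparable to a small constant. In each $Q$ choose a corner square $Q'$ of side $b/4$ with $d_Q:=\mathrm{dist}(Q',\mathcal S)\ge b/4$. Put $\phi_Q=|Q'|^{-1/2}e^{iA(x_Q)\cdot x}1_{Q'}$. Poincaré's inequality, applied to $e^{-iA(x_Q)\cdot x}\psi$, gives

$$\|\psi\|_Q^2\le C|\langle\phi_Q,\psi\rangle|^2+Cb^2\|\nabla_A\psi\|_Q^2+Cb^4B^2\|\psi\|_Q^2 .$$

Let $\psi$ be an eigenfunction with eigenvalue in $J$. Testing its equation with $w\psi$ gives $\int w|\nabla_A\psi|^2\le CB\int w|\psi|^2$. Multiply the displayed inequality by $w(x_Q)$ and sum over $Q$. Since $b^2B$ is small, the last two terms are absorbed in the left side. Summing over eigenfunctions, we obtain

$$\mathrm{Tr}\big(w1_J(H_\Lambda)\big)\le C\sum_Qw(x_Q)\langle\phi_Q,1_J(H_\Lambda)\phi_Q\rangle .$$

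By (V1), some $v(\cdot-j)$ with $j\in\bar\Lambda$ is at least $c\,d_Q^2$ on $Q'$. By (3.1), the mean of the last scalar product is at most $C|J|d_Q^{-2}$. The sum of $d_Q^{-2}$ over a unit square is at most $Cb^{-2}\log(1/b)\le CB\log B$. ∎

**Corollary 3.2.** *Let $|E|\le6$.*

*(a) For $0<\delta\le1$, $\ \mathbb P_\mu\{\mathrm{dist}(E,\mathrm{spec}\,H_\Lambda)\le\delta\}\le C\delta|\Lambda|B\log B$.*

*(b) Let $S\subset\mathbb Z^2$ be finite, $U=\sum_{i\in S}u(\cdot-i)$, $|\lambda_i|\le M$ and $0<t_*\le M$. Let $N$ be the number of $t\in[-t_*,t_*]$, counted with multiplicity, for which $E$ is an eigenvalue of $H_\Lambda+tU$. Then $\mathbb E_\mu N\le Ct_*|S|B\log B$.*

*Proof.* For (a), take $w=1$.

For (b), part (a) shows that almost surely $E$ is not an eigenvalue at $t=0,\pm t_*$. The eigenvalues can be labeled as analytic nondecreasing functions of $t$, with derivatives $\langle\psi,U\psi\rangle$. A branch that meets $E$ does so once. Hence, for every sufficiently short interval $J\ni E$,

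$$N|J|=\int_{-t_*}^{t_*}\mathrm{Tr}\big(U1_J(H_\Lambda+tU)\big)\,dt .$$

Now use $U\le Cw$ with $w=\sum_{i\in S}e^{-|x-i|}$, Theorem 3.1, and Fatou's lemma as $|J|\to0$. ∎

## 4 Percolation Theory and Decay Estimates

Throughout this section,

$$B^{-1+\kappa}\le\varepsilon\le3,\qquad \ell=\lceil B^\sigma\varepsilon^{-4/3}\rceil .$$

Thus $B^\sigma/5\le\ell\le B^{3/2}$.

### 4.1 Percolation Estimates

Each saddle is the midpoint of an edge of $\mathbb Z^2$, called *primal*, and of the *dual* edge that crosses it. The *height* of an edge is the value of $V_\omega$ at its midpoint. A site $i$ thus owns two primal and two dual edges, all of height $\lambda_i$.

The primal edges of two distinct sites $i,j$ have a common endpoint exactly when $i-j\in\{\pm e_1,\pm e_2,\pm(e_1-e_2)\}$. The same is true of their dual edges. This adjacency makes $\mathbb Z^2$ a triangular lattice, and paths of sites will always refer to it. A path of sites is followed, within distance $2$, by a connected union of its primal edges, and also by one of its dual edges.

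We use planar duality and the following two facts about site percolation on this lattice [Ke, SW, No].

**(P1)** Let $\delta,c_1>0$. There are $C,c>0$ such that, for $0<\varepsilon\le3$ and density $p\le\frac12-c_1\varepsilon$, the origin is connected to distance $a$ with probability at most $C\exp(-c\,\varepsilon^{4/3+\delta}a)$.

**(P2)** Let $\delta>0$. There are $K_0\ge8$ and $a_0$ such that, at $p=\frac12$ and for all $a\ge a_0$, the annulus $\Lambda_{K_0a/2}\setminus\Lambda_{2a}$ is crossed by four arms of alternating colors with probability at most $\frac12K_0^{-5/4+\delta}$.

Call a site $i$ *low* if $\lambda_i\le\varepsilon/2$. We also use a second classification into three *types*. The site is *closed* if $\lambda_i<-\varepsilon$, *open* if $\lambda_i>3\varepsilon/2$, and *free* otherwise.

**Lemma 4.1.** *Let $\mathcal P_R$ be the event that no path of closed sites, and no path of non-low sites, has diameter at least $\ell$ and meets $\Lambda_{3R}$. Then $\mathbb P(\mathcal P_R)\ge1-\exp(-B^{\sigma/3})$.*

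*Proof.* Both kinds of sites have density at most $\frac12-c\varepsilon$. By (P1) with $\delta=\sigma/2$, the complement has probability at most $CR^2\exp(-cB^{\sigma/2})$. By (2.1), $\log R\le B^{\sigma/4}$. ∎

Open sites do not percolate. We next show that very few free sites need to be added to them in order to cross the sample.

A *coloring* declares each free site open or closed. The coloring according to the sign of $\lambda_i$ is critical percolation. A site is *$a$-important* if, in some coloring, four alternating arms join its neighbors to distance $a$. This event is independent of the site's own type. We denote its probability by $\pi(a)$.

Put $X=\lceil5R/2\rceil+2$ and $\mathcal R=[-X,X]\times[2\ell,5\ell]$. Let $S$ be the set of free, $\ell/2$-important sites of $\mathcal R$. It depends only on the types.

**Lemma 4.2.** *(a) $\mathbb E|S|\le CB^{2\sigma}\varepsilon^{4/3}R$.*

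*(b) On $\mathcal P_R$, the rectangle $\mathcal R$ is crossed from left to right by a path of sites that are open or belong to $S$.*

*Proof.* We use a standard consequence of duality. Suppose a site is pivotal for a crossing of a rectangle, or for four alternating arms in an annulus, and lies at distance at least $a$ from the boundary. Then it has four alternating arms to distance $a/2$. Otherwise the path through it could be rerouted locally.

(a) We adapt the stability argument of [GPS]. Suppose that some coloring has four alternating arms across $\Lambda_{K_0a}\setminus\Lambda_a$. Change the free sites of $\Lambda_{K_0a/2}\setminus\Lambda_{2a}$, one at a time, to their critical colors. Either the arms survive, so that the critical coloring has four arms across the smaller annulus, or one of these sites is pivotal and hence $a/2$-important. A site is free with probability at most $C\varepsilon$. By independence and (P2),

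$$\pi(K_0a)\le\pi(a)\Big[\tfrac12K_0^{-5/4+\delta}+C(K_0a)^2\,\varepsilon\,\pi(a/2)\Big].$$

Induction along $a=a_0K_0^k$ gives $\pi(a)\le Ca^{-5/4+\delta}$ as long as $\varepsilon a^{3/4+\delta}\le c$. Since $\pi$ is decreasing, a small choice of $\delta$ gives $\pi(a)\le C\varepsilon^{5/3-\sigma}$ for all $a\ge\varepsilon^{-4/3}$. Therefore

$$\mathbb E|S|\le CR\ell\,\varepsilon\,\varepsilon^{5/3-\sigma}\le CB^{2\sigma}\varepsilon^{4/3}R .$$

(b) Suppose not. Then $\mathcal R$ has a top-to-bottom crossing $\gamma$ made of closed sites and of free sites outside $S$. Let $\mathcal R'=[-X-\ell,X+\ell]\times[2\ell,5\ell]$, and color all free sites open. On $\mathcal P_R$ there is an open left-to-right crossing of $\mathcal R'$ inside the strip $3\ell\le x_2\le4\ell$.

Close the free sites of $\gamma$ that lie outside this strip. The crossing survives. Then close those inside the strip, one at a time. At the end $\gamma$ is closed, and $\mathcal R'$ has no open left-to-right crossing. One of the latter sites was therefore pivotal. It is at distance at least $\ell$ from $\partial\mathcal R'$, so it belongs to $S$. This is a contradiction. ∎

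### 4.2 Decay Estimates

The remaining results of this section are deterministic. They hold for all couplings in $[-M,M]$ and all $|E|\le6$.

A primal edge is a *barrier* if its height is at least $E+\varepsilon/2$. A dual edge is a *barrier* if its height is at most $E-\varepsilon/2$. We write $\Gamma^a$ for the $a$-neighborhood of a set $\Gamma$.

**Lemma 4.3.** *There is $c_0>0$ with the following property. Let $r=c_0\sqrt\varepsilon$, and let $\Gamma$ be contained in a union of barriers. Then $V_\omega-E\ge\varepsilon/4$ within $4r$ of a primal barrier, and $V_\omega-E\le-\varepsilon/4$ within $4r$ of a dual barrier. If $(H_\omega-E)\psi=f$ on $\Gamma^{3r}$, then*

$$\|\psi\|_{\Gamma^r}+\|\nabla_A\psi\|_{\Gamma^r}\le B^C\big(\|f\|_{\Gamma^{3r}}+e^{-cB\varepsilon}\|\psi\|_{\Gamma^{3r}}\big).\tag{4.1}$$

*Proof.* Let $x$ lie on a barrier, at distance $d\le\frac12$ from its midpoint, and put $F=V_\omega-E$. We have $V_0(x)=\pm2\sin^2\pi d$, with the upper sign for a primal edge. By (V1) and (V2),

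$$\pm F(x)\ge\varepsilon/2+7d^2,\qquad|\nabla F(x)|\le Cd .$$

Hence, for complex $\zeta$ with $|\zeta-x|\le10r$,

$$|F(\zeta)-F(x)|\le C(dr+r^2)\le Cc_0|F(x)| .$$

For small $c_0$ this proves the first assertion. It also shows that Lemma A.1 applies at every $y\in\Gamma^{2r}$, with $Br^2=c_0^2B\varepsilon$. Square the estimate of that lemma, integrate over $y\in\Gamma^{2r}$, and apply (2.3). ∎

We fix a smooth mollifier supported in the disc of radius $r$, and write $\theta_\Omega$ for its convolution with $1_\Omega$. We may assume that $r<1/10$.

**Proposition 4.4.** *Let $\varepsilon\le E\le2\varepsilon$. Assume that $\mathcal P_R$ holds and that $G=(H_{\Lambda_{3R}}-E)^{-1}$ satisfies $\|G\|\le R^{41}$. Then every solution of $(H_\omega-E)\psi=0$ in $\Lambda_{2R}$ satisfies*

$$\|\psi\|_{\Lambda_R}\le\exp\big(-cB^{1-\sigma}\varepsilon^{7/3}R\big)\|\psi\|_{\Lambda_{2R}} .$$

*Proof.* On $\mathcal P_R$, each concentric square annulus of width $\ell+2$ in $\Lambda_{2R}$ contains a circuit of low sites. The dual edges of low sites are barriers. We thus obtain $k\ge R/(3\ell)$ nested domains

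$$\Lambda_{R+1}\subset\Omega_1\subset\dots\subset\Omega_k\subset\Lambda_{2R-1},$$

whose boundaries consist of barriers and are at mutual distance at least $1$. Put $\theta_j=\theta_{\Omega_j}$. Then $\theta_j\psi=G[H_A,\theta_j]\psi$. By (4.1),

$$\|\theta_j\psi\|\le R^{41}B^Ce^{-cB\varepsilon}\|\theta_{j+1}\psi\|\le e^{-cB\varepsilon/2}\|\theta_{j+1}\psi\| ,$$

since $B\varepsilon\ge B^\kappa\gg\log R$. Iterating gives the result. ∎

### 4.3 Transmission Estimates

We now show that a wave is transmitted between a primal and a dual barrier, whatever happens in the region between them.

**Proposition 4.5.** *Let $\varepsilon\le1$. Suppose that two simple polygonal arcs $\Gamma_\pm$ cross the slab $|x_1|\le5R/2$ and lie in $\{1\le\pm x_2\le R/2\}$. Suppose that $\Gamma_+$ runs along primal barriers and $\Gamma_-$ along dual barriers. If $G=(H_{\Lambda_{3R}}-E)^{-1}$ satisfies $\|G\|\le R^5$, then $T_R(E)\ge R^{-C_1}$ for a constant $C_1$.*

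*Proof.* **1.** The arcs divide the slab into an upper part $\Omega_+$, a middle part $\Omega_0$ and a lower part $\Omega_-$. Define

$$W=V_\omega-E\ \text{ on }\ \Omega_0\cup\Gamma_+^{4r}\cup\Gamma_-^{4r},\qquad W=\mathrm{sgn}\,x_2\ \text{ elsewhere}.$$

Let $\tau$ be a smooth, odd, nondecreasing function equal to $1$ on $[1,\infty)$, and let $0<\eta\le\frac12$. Lemma A.2 gives $\psi$ with $\|\psi\|=1$ and

$$(h+W)\psi=-i\eta\,\tau(x_1)\psi .$$

Take the scalar product with $\tau(x_1)\psi$ and pass to imaginary parts. With $\Sigma=\{|x_1|\le2\}$, inequality (2.3) gives

$$\eta\|\tau\psi\|^2=\Big|\mathrm{Im}\int\tau'(x_1)\,\bar\psi\,(\nabla_A\psi)_1\Big|\le CB^{1/2}\|\psi\|_\Sigma^2 .$$

Since $\|\tau\psi\|^2\ge1-\|\psi\|_\Sigma^2$, it follows that

$$\|\psi\|_\Sigma\ge\eta^{1/2}R^{-1}.\tag{4.2}$$

**2.** Let $\vartheta(x_1)$ be a smooth cutoff, equal to $1$ for $|x_1|\le5R/2-2$ and to $0$ for $|x_1|\ge5R/2-1$. For $\alpha\in\{+,0,-\}$ put $\psi_\alpha=\vartheta\,\theta_{\Omega_\alpha}\psi$. Then $\psi=\sum_\alpha\psi_\alpha$ on $\Sigma$, and $(h+W)\psi_\alpha=e_\alpha+f_\alpha$, where

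$$e_\alpha=-i\eta\tau\psi_\alpha+\vartheta[H_A,\theta_{\Omega_\alpha}]\psi,\qquad f_\alpha=[H_A,\vartheta]\theta_{\Omega_\alpha}\psi .$$

By (4.1), $\|e_\alpha\|\le B^C(\eta+e^{-cB\varepsilon})$. The function $f_\alpha$ is supported in $|x_1|\ge5R/2-2$, and $\|f_\alpha\|\le B^C$.

On the support of $\psi_0$ we have $W=V_\omega-E$. Hence $\psi_0=G(e_0+f_0)$, and

$$\|\psi_0\|_\Sigma\le R^5\|e_0\|+T_R(E)\|f_0\| .$$

On the support of $\psi_\pm$ we have $\varepsilon/4\le\pm W\le C$, by Lemma 4.3. Extend $W$ from this support by the constant $\pm1$, and call the result $W_\pm$. Then $G_\pm=(h+W_\pm)^{-1}$ exists, with $\|G_\pm\|\le4/\varepsilon$ and $\|\nabla_AG_\pm\|\le CB^{1/2}/\varepsilon$. The Combes–Thomas conjugation therefore gives decay of $G_\pm$ at the rate $c\varepsilon B^{-1/2}\ge cR^{-3/4}$. Thus

$$\|\psi_\pm\|_\Sigma\le B^C\big(\|e_\pm\|+e^{-cR^{1/4}}\big).$$

**3.** Adding these bounds and using (4.2), we find, for a constant $C_2$,

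$$\eta^{1/2}R^{-1}\le R^{C_2}\big(\eta+e^{-cB\varepsilon}+e^{-cR^{1/4}}+T_R(E)\big).$$

Both exponentials are smaller than any fixed power of $1/R$. The choice $\eta=R^{-2C_2-4}$ gives $T_R(E)\ge\eta$. ∎

## 5 Proof of the Main Theorems

*Proof of Theorem 2.1.* Choose $\varepsilon_0\le M/100$ so that $g\ge g(0)/2$ on $[-2\varepsilon_0,2\varepsilon_0]$. Put $\varepsilon=E$ and $\Lambda=\Lambda_{3R}$.

**1.** By Corollary 3.2(a), $G=(H_\Lambda-E)^{-1}$ satisfies $\|G\|\le R^5$ with probability at least $1-R^{-2}$. On this event and $\mathcal P_R$, apply Proposition 4.4 to $\psi=Gf$, with $f$ supported outside $\Lambda_{2R}$. Since $B^{1-\sigma}\varepsilon^{7/3}R\ge R^{1/3}\gg\log R$, this gives the upper bound in (2.2).

**2.** For the lower bound, take $S$ from Lemma 4.2 and define

$$U=\sum_{i\in S}u(\cdot-i),\qquad G_t=(H_\Lambda+tU-E)^{-1},\qquad\mathcal T(t)=1_{\Lambda_R}G_t1_{\Lambda\setminus\Lambda_{2R}} .$$

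Adding $tU$ raises $\lambda_i$ by $t$ for $i\in S$. Put $t_0=3\varepsilon$ and $t_*=100\varepsilon$, and let $N$ be as in Corollary 3.2(b). Let $\mathcal G$ be the event that $\mathcal P_R$ holds and

$$\|G_0\|\le R^5,\qquad\|G_{t_0}\|\le R^5,\qquad N\le N_0:=B^{1+3\sigma}\varepsilon^{7/3}R .$$

The set $S$ does not depend on the $\mu_j$, so Corollary 3.2 applies conditionally on the $\lambda_i$. By Lemma 4.2(a),

$$\mathbb EN\le CB^{1+2\sigma}(\log B)\,\varepsilon^{7/3}R .$$

Hence $\mathbb P(\mathcal G)\ge1-B^{-\sigma/2}$. Note also that $1\le N_0\le R^2$.

Assume $\mathcal G$. At $t=t_0$ all couplings still lie in $[-M,M]$, and the primal edges of open sites and of sites in $S$ are barriers. Lemma 4.2(b) then provides an arc $\Gamma_+$. The rectangle $[-X,X]\times[-2\ell,-\ell]$ is disjoint from $S$, and on $\mathcal P_R$ it has a low left-to-right crossing. This provides $\Gamma_-$. By Proposition 4.5,

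$$\|\mathcal T(t_0)\|\ge R^{-C_1}.\tag{5.1}$$

**3.** We remove the poles of $\mathcal T$. The operator $K=U^{1/2}G_0U^{1/2}$ is compact and self-adjoint, and

$$G_t=G_0-t\,G_0U^{1/2}(1+tK)^{-1}U^{1/2}G_0 .$$

Let $t_1,\dots,t_N$ be the values counted by $N$. By the Birman–Schwinger principle, the numbers $-1/t_j$ are the eigenvalues of $K$ of modulus at least $1/t_*$. Set

$$p(t)=\prod_{j=1}^N\frac{t-t_j}{t_*}.$$

Consider complex $t$ with $|t|\le t_*/2$. Each factor of $p$ has modulus at most $3/2$. The eigenvalue $-1/t_j$ contributes $t_j/(t_j-t)$ to $(1+tK)^{-1}$, and this pole is cancelled by a factor of $p$. Every other eigenvalue contributes at most $2$. So $p\mathcal T$ is holomorphic on this disc, and

$$\|p(t)\mathcal T(t)\|\le2^NR^{11},\qquad|t|\le t_*/2.\tag{5.2}$$

Since $\|G_{t_0}\|\le R^5$, we have $|t_0-t_j|\ge R^{-5}/\|U\|$. Therefore

$$|p(t_0)|\ge R^{-6N}.\tag{5.3}$$

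**4.** Let $k=\lceil C_3N_0\log R\rceil\le R^3$, with $C_3$ a large constant, and let $\delta=R^{-20k}$. We claim that on $\mathcal G$ the set

$$Z=\{t\in[0,R^{-4}]:\ \|\mathcal T(t)\|\le\delta\}$$

has Lebesgue measure at most $R^{-5}$.

If not, we can choose $s_1,\dots,s_k\in Z$ at mutual distance at least $R^{-9}$. Hermite's interpolation formula gives

$$(p\mathcal T)(t_0)=\sum_{i=1}^k(p\mathcal T)(s_i)\prod_{j\ne i}\frac{t_0-s_j}{s_i-s_j}+\frac1{2\pi i}\oint_{|t|=50\varepsilon}\frac{(p\mathcal T)(t)}{t-t_0}\prod_{j=1}^k\frac{t_0-s_j}{t-s_j}\,dt .$$

Each ratio in the last product has modulus at most $3/49<1/10$. By (5.2) and (5.3),

$$\|\mathcal T(t_0)\|\le(2R^6)^N\big(kR^{9k}\delta+2R^{11}10^{-k}\big).$$

For large $C_3$ this contradicts (5.1), which proves the claim.

**5.** It remains to pass from most small $t$ to $t=0$. Condition on the types of all sites. This fixes $S$, and the couplings remain independent. For $i\in S$, the conditional density of $\lambda_i$ is proportional to $g$ on $[-\varepsilon,3\varepsilon/2]$. Translation by $t$ changes this law by at most $Ct/\varepsilon$ in total variation. Since $|S|\le CR^2$, we obtain, for $0\le t\le R^{-4}$,

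$$\mathbb P\{\|\mathcal T(0)\|\le\delta\}\le\mathbb P\{\|\mathcal T(t)\|\le\delta\}+CR^{-2}/\varepsilon .$$

Average over $t\in[0,R^{-4}]$ and use step 4:

$$\mathbb P\{T_R(E)\le\delta\}\le R^4\,\mathbb E|Z|+R^{-1}\le\mathbb P(\mathcal G^c)+2R^{-1}.$$

Finally, by (2.1),

$$\log(1/\delta)\le CN_0\log^2R\le B^{1+4\sigma}\varepsilon^{7/3}R.\tag{5.4}$$

This proves the lower bound in (2.2). The exceptional events have total probability at most $B^{-\sigma/4}$. The last assertion of the theorem follows because $\kappa$ is arbitrary. ∎

We can now justify the second remark of section 2. Take a smooth cutoff $\theta$, equal to $1$ on $\Lambda_{2R+1}$ and supported in $\Lambda_{2R+2}$. For $z=E+i\eta$,

$$\theta(H_\Lambda-z)^{-1}=(H_\omega-z)^{-1}\theta+(H_\omega-z)^{-1}[H_A,\theta](H_\Lambda-z)^{-1}.$$

When $\|G\|\le R^5$, this gives

$$T_R(E)\le R^6\liminf_{\eta\downarrow0}\big\|1_{\Lambda_R}(H_\omega-E-i\eta)^{-1}1_{\mathbb R^2\setminus\Lambda_{2R}}\big\|.\tag{5.5}$$

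The margin in (5.4) absorbs the factor $R^6$.

*Proof of Theorem 2.2.* We use the multi-scale analysis of von Dreifus and Klein [DK]. We give the details, because the decay rate must be preserved uniformly in $B$. It suffices to treat one interval $I=[\varepsilon,2\varepsilon]$. In this proof $|\cdot|$ is the maximum norm, and $\|\psi\|_x=\|\psi\|_{\Lambda_1(x)}$ for $x\in\mathbb Z^2$.

**1.** Put $L_0=3\lceil B^2\rceil$ and $L_{k+1}=\lceil L_k^{3/2}\rceil$. Consider the Dirichlet operators on $\Lambda_a(x)$, for integers $1\le a\le L_k$, with all couplings outside $\Lambda_{2L_k}(x)$ replaced by zero. Call $x$ *$k$-resonant* at $E$ if one of them has an eigenvalue within $2L_k^{-40}$ of $E$. The discarded couplings change these operators by at most $Ce^{-L_k/2}$. So if $x$ is not $k$-resonant, the true operators have resolvents bounded by $L_k^{40}$.

We define good points at a given energy recursively.

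- A point $x$ is *$0$-good* if it is not $0$-resonant and the translate of $\mathcal P_{L_0/3}$ to $x$ holds.
- A point $x$ is *$(k+1)$-good* if it is not $(k+1)$-resonant and $\Lambda_{L_{k+1}}(x)$ does not contain four $k$-bad points at mutual distance greater than $4L_k$.

Being $k$-good depends only on the couplings in $\Lambda_{2L_k}(x)$.

**2.** We claim that, for $|x-x'|>4L_k$,

$$\mathbb P\{\text{for some }E\in I,\ x\text{ and }x'\text{ are both }k\text{-bad}\}\le L_k^{-30}.\tag{5.6}$$

By Theorem 3.1, the operators attached to $x$ have, on average, at most $L_k^4$ eigenvalues in $[-10,10]$. They are independent of the operators attached to $x'$. Applying Theorem 3.1 to the latter, we see that both points are $k$-resonant at a common $E\in I$ with probability at most $L_k^{-32}$.

For $k=0$, the claim now follows from Lemma 4.1. In the inductive step, four separated $k$-bad points form two independent pairs. They therefore occur in one of the two boxes with probability at most $CL_{k+1}^8L_k^{-60}\le CL_{k+1}^{-32}$. This proves (5.6).

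**3.** Put $m_0=B^{1-2\sigma}\varepsilon^{7/3}$. We claim that there are numbers $m_k\ge m_0/2$ with the following property. If $x$ is $k$-good at $E\in I$ and $(H_\omega-E)\psi=0$, then

$$\|\psi\|_x\le e^{-m_kL_k}\max_{|y-x|\le L_k}\|\psi\|_y.\tag{5.7}$$

For $k=0$ this follows from Proposition 4.4.

Let $x$ be $(k+1)$-good, and write $l=L_k$, $L=L_{k+1}$ and $\mathcal M(a)=\max_{|y-x|\le a}\|\psi\|_y$. Suppose that $a+l+2\le L$ and that all $y$ with $|y-x|=a+2$ are $k$-good. Cut off $\psi$ in the shell $a+1<|y-x|<a+3$, and apply the resolvent on $\Lambda_{a+3}(x)$. By (2.3) and (5.7),

$$\mathcal M(a)\le L^C\max_{|y-x|=a+2}\|\psi\|_y\le L^Ce^{-m_kl}\mathcal M(a+l+2).$$

The $k$-bad points lie within $4l$ of at most three points, so they exclude at most $27l$ values of $a$. The inequality can thus be applied at least $(L-30l)/(l+2)$ times. This gives (5.7) at the next scale, with

$$m_{k+1}=\big(m_k-Cl^{-1}\log l\big)\big(1-Cl^{-1/2}\big).$$

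Since $L_0\ge B^2$ and $m_0\ge B^{-4/3}$, we have $m_k\ge m_0/2$ for all $k$.

**4.** Let $\psi\ne0$ be a polynomially bounded solution at some $E\in I$, and choose $x_0$ with $\|\psi\|_{x_0}>0$. By (5.7), $x_0$ is $k$-bad for all large $k$.

By (5.6) and the Borel–Cantelli lemma, the following holds almost surely, for all such $\psi$, $E$ and $x_0$. For large $k$, every $y$ with $4L_k<|y-x_0|\le20L_{k+1}$ is $k$-good at $E$.

If $10L_k<|x-x_0|\le10L_{k+1}$, we may then iterate (5.7) a total of $\lfloor|x-x_0|/(2L_k)\rfloor$ times, starting from $x$. We obtain $\|\psi\|_x\le e^{-m_0|x-x_0|/6}$ for large $|x|$. This is stronger than the asserted decay.

Spectrally almost every energy has a polynomially bounded solution [KKS]. We have shown that in $I$ all such solutions are eigenfunctions, so the spectrum in $I$ is pure point. ∎

## 6 Appendix

The first lemma gives tunneling of the sharp order. The use of analyticity in the angular variable goes back to the Gaussian decay estimates of Erdős and Nakamura [Er, Na].

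**Lemma A.1.** *There are $\beta_0,c,C>0$, depending only on $n$, with the following property. Let $r\le1$ and $Br^2\ge C$, and let $D$ be the disc of center $y$ and radius $r$. Let $F$ be real on $D$ and holomorphic on the complex ball $|\zeta-y|<5r$. Suppose that*

$$B^{-1}\le|F(y)|\le B,\qquad|F-F(y)|\le\beta_0|F(y)|\ \text{ on this ball}.$$

*If $\psi\in H^2(D)$ and $f=(h+F)\psi$, then*

$$|\psi(y)|\le B^C\big(\|f\|_D+e^{-cBr^2}\|\psi\|_D\big).$$

*Proof.* By a magnetic translation we may take $y=0$. Write $F_0=F(0)$ and $\rho=|x|$. Let $\mathcal L=x_1p_2-x_2p_1$ be the angular momentum. In the sector $\mathcal L=m$,

$$H_A=-\partial_\rho^2-\rho^{-1}\partial_\rho+(m/\rho-B\rho/2)^2 .$$

Let $\Pi$ be the projection onto $\mathcal L\le m_*:=Br^2/256$. In these sectors,

$$(m/\rho-B\rho/2)^2\ge(Br/32)^2\quad\text{for }\rho\ge r/8.\tag{A.1}$$

Let $P'$ be the projection onto the Landau levels $0,\dots,n$. Choose $\beta\in(0,1/64]$ with $(32\beta)^2\le1/(4n+6)$, and define the radial weights

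$$\Psi=\tfrac{Br}{64}\min\{(\rho-r/8)_+,\,r\},\qquad\Phi=\beta Br\min\{(\rho-r/4)_+,\,r/2\}.$$

**1.** Let $\varphi$ be a normalized eigenfunction of $H_A$ in a sector $m\le m_*$, with eigenvalue at most $E_n(B)$. Agmon's identity gives

$$\int\big[(m/\rho-B\rho/2)^2-E_n(B)-|\nabla\Psi|^2\big]e^{2\Psi}|\varphi|^2\le0 .$$

By (A.1), $\|e^\Psi\varphi\|_{\{\rho>r/8\}}\le1$ when $Br^2$ is large. Each sector contains at most $n+1$ such orthonormal eigenfunctions. Also $\Phi\le\Psi-Br^2/512$ wherever $\Phi\ne0$. Hence

$$\delta_0:=\|(e^\Phi-1)P'\Pi\|\le Ce^{-Br^2/512}.$$

**2.** We claim that every compactly supported $\varphi\in H^2\cap\mathrm{Ran}\,\Pi$ satisfies

$$|F_0|\,\|e^{-\Phi}\varphi\|\le C_4\|e^{-\Phi}(h+F_0)\varphi\|,\tag{A.2}$$

with $C_4$ depending only on $n$.

Put $q=(h+F_0)\varphi$, $Y=\|e^{-\Phi}q\|$ and $\tilde\varphi=e^{-\Phi}\varphi$. Since $|F_0|\le B$, step 1 gives $\|P'\varphi\|\le|F_0|^{-1}\|P'q\|\le2Y/|F_0|$. Consequently

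$$\|P'\tilde\varphi\|\le2Y/|F_0|+\delta_0\|\tilde\varphi\| .$$

Checking each Landau level shows that $h+F_0+(2n+2)BP'\ge H_A/(2n+3)$. By (A.1), $|\nabla\Phi|^2\le H_A/(4n+6)$ on $\mathrm{Ran}\,\Pi$. Therefore

$$Y\|\tilde\varphi\|\ge\langle\tilde\varphi,(h+F_0-|\nabla\Phi|^2)\tilde\varphi\rangle\ge\frac{B}{4n+6}\|\tilde\varphi\|^2-(2n+2)B\|P'\tilde\varphi\|^2 .$$

As $\delta_0$ is small and $|F_0|\le B$, the last two inequalities give (A.2).

**3.** Let $\chi$ be a radial cutoff, equal to $1$ for $\rho\le r/2$ and to $0$ for $\rho\ge3r/4$. Put $\phi=\chi\psi$, so that

$$(h+F_0)\phi=\chi f-(F-F_0)\phi+[H_A,\chi]\psi .$$

The contraction $\mathcal D=2^{-\max(\mathcal L,0)}$ commutes with $h$ and with radial functions.

Expand $F=\sum F_{jk}z^j\bar z^k$, where $z=x_1+ix_2$. Cauchy's estimates give $|F_{jk}|\le\beta_0|F_0|(4r)^{-j-k}$ for $(j,k)\ne(0,0)$. Multiplication by $z^j\bar z^k$ shifts $\mathcal L$ by $j-k$, and is bounded by $r^{j+k}$ on $D$. Hence

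$$\|e^{-\Phi}\mathcal D(F-F_0)\phi\|\le\sum_{(j,k)\ne(0,0)}|F_{jk}|(2r)^{j+k}\|e^{-\Phi}\mathcal D\phi\|\le3\beta_0|F_0|\,\|e^{-\Phi}\mathcal D\phi\|.\tag{A.3}$$

Apply (A.2) to $\Pi\mathcal D\phi$, and use $\|(1-\Pi)\mathcal D\|\le2^{-m_*}$. On the support of $\nabla\chi$ we have $\Phi\ge\beta Br^2/4$, and the commutator is controlled by (2.3). If $3\beta_0C_4\le\frac12$, the term (A.3) is absorbed, and we obtain

$$\|e^{-\Phi}\mathcal D\phi\|\le B^C\big(\|f\|_D+e^{-cBr^2}\|\psi\|_D\big).\tag{A.4}$$

**4.** Let $\psi_0$ be the angular average of $\psi$. Then $\psi_0(0)=\psi(0)$, and $h\psi_0$ is the angular average of $f-F\psi$. On the disc $\rho<r/4$ we have $\Phi=0$ and $\chi=1$. By (A.3) and (A.4), the $L^2$ norms of $\psi_0$ and $h\psi_0$ on this disc are bounded by the right side of (A.4), with a larger $C$. Interior elliptic regularity and the embedding $H^2\subset C^0$ complete the proof. ∎

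The second lemma is an index theorem of Callias type [Ca]. We reduce it to the index of a Landau projection computed in [ASS].

**Lemma A.2.** *Let $W$ be bounded, real, and equal to $\mathrm{sgn}\,x_2$ outside a compact set. Let $\tau$ be as in the proof of Proposition 4.5. For large $B$ and every $\eta\in(0,\frac12]$, the operator*

$$\mathcal H_\eta=h+W+i\eta\,\tau(x_1)$$

*on the domain of $H_A$ is Fredholm of index $1$. In particular, it has a nontrivial kernel.*

*Proof.* Bounded potentials of compact support are relatively compact, so we may take $W=\mathrm{sgn}\,x_2$.

Choose smooth functions with $\sum_{k=1}^4\chi_k^2=1$. Outside a disc, let them be homogeneous of degree zero and supported in cones of half-angle $\pi/3$ about $\pm e_1$ and $\pm e_2$. Far out in these cones, $\mathcal H_\eta$ coincides with

$$h+W\pm i\eta\qquad\text{or}\qquad h\pm1+i\eta\tau ,$$

respectively. These four operators are invertible; call their inverses $\mathcal G_k$. The commutators $[H_A,\chi_k]$ are relatively compact, because their coefficients vanish at infinity. So $\sum_k\chi_k\mathcal G_k\chi_k$ is a two-sided parametrix. Thus $\mathcal H_\eta$ is Fredholm, and its index does not depend on $\eta$.

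Take $\eta=\frac12$ and $F=\mathrm{sgn}\,x_2+\frac i2\tau(x_1)$. Let $P$ be the projection onto the $n$th Landau level. The compression of $h+F$ to $\mathrm{Ran}(1-P)$ has an inverse of norm at most $1/B$. By the Schur complement formula, the index of $\mathcal H_\eta$ equals that of $PFP+Y$ on $\mathrm{Ran}\,P$, where $\|Y\|\le4/B$.

Let $\Theta=(x_2-ix_1)/|x|=-iz/|z|$. The commutator $[P,\Theta]$ is compact, since $P$ has a Gaussian kernel and the local oscillation of $\Theta$ vanishes at infinity. Hence $P\Theta P$ is unitary modulo compact operators. It raises the angular momentum by one, so it is a unilateral weighted shift of index $-1$.

Outside a compact set,

$$\mathrm{Re}(\Theta F)=\frac{|x_2|+\frac12x_1\tau(x_1)}{|x|}\ge\frac13 .$$

Therefore $P\Theta P(PFP+Y)$ is a compact perturbation of an operator with strictly positive real part, and has index $0$. It follows that $PFP+Y$ has index $1$. ∎
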